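\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cW}{\mathcal W}
\newcommand{\dd}{\,\mathrm d}

\title{The stochastic geyser problem with bounded errors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A random walk with unknown step law $F$ is observed up to bounded errors, which may depend on the whole walk. B\'artfai showed that $F$ can be recovered if it has a moment generating function, and Hal\'asz and Major showed that it cannot be recovered in general. We determine exactly which laws are recoverable. Recovery fails if and only if $F([x-L,x+L])\ge e^{-\omega(x)}$ for some $L$ and some nonnegative Lipschitz function $\omega$ with $\int\omega(x)(1+x^2)^{-1}\dd x<\infty$. No moment or regularity assumption is made on $F$. First, we show that a single estimator, which does not know the error bound, is strongly consistent at every law without such a lower bound. Second, for every remaining law, we use the Beurling--Malliavin theorem to construct a different random walk that stays within a bounded distance forever. The results also give the critical size of the errors up to an absolute constant.
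\end{abstract}

\section{Introduction}

R\'enyi's stochastic geyser problem asks whether the law of the gaps between the eruptions of a geyser can be inferred when only the day of each eruption is recorded. The errors are as large as the gaps themselves, so the empirical distribution is of no direct use. \emph{Which laws can be recovered from their partial sums in spite of bounded errors?} The classical answers are a sufficient condition \cite{Bar} and a counterexample \cite{HM}. We give a necessary and sufficient condition.

Let $X_1,X_2,\dots$ be i.i.d.\ with law $F$ on $\R$, and let $S_n=X_1+\dots+X_n$. We observe a sequence $(Z_n)$ with
\begin{equation}\label{eq:model}
\sup_n|Z_n-S_n|<\infty\quad\text{almost surely}.
\end{equation}
Nothing else is assumed about the errors. For a second law $G$ we write $Y_i$ for the steps and $T_n$ for the partial sums. We set $S_0=T_0=Z_0=0$.

\begin{definition}[Recovery and confusion]
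Estimators $\hat F_n=\hat F_n(Z_1,\dots,Z_n)$ \emph{recover} $F$ if, for all errors as in \eqref{eq:model}, the event that $\hat F_n\to F$ weakly has probability one when the step law is $F$, and probability zero under any other step law. Two laws $F$ and $G$ are \emph{$C$-confusable} if their walks can be coupled so that $\sup_n|S_n-T_n|\le C$ almost surely.
\end{definition}

A law that is confusable with a different law cannot be recovered, because $(T_n)$ is then both a perturbed $F$-walk and an exact $G$-walk. To say when this happens, let $\cW$ be the class of Lipschitz functions $\omega:\R\to[0,\infty)$ with
\[
\int_\R\frac{\omega(x)}{1+x^2}\dd x<\infty .
\]

\begin{definition}[Thick and thin laws]
For $L>0$, a law $F$ is \emph{$L$-thick} if there is an $\omega\in\cW$ such that
\begin{equation}\label{eq:thick}
F([x-L,x+L])\ge e^{-\omega(x)}\qquad\text{for all }x\in\R.
\end{equation}
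It is \emph{thick} if it is $L$-thick for some $L$, and \emph{thin} otherwise.
\end{definition}

\paragraph{Contributions}
Our main result is the following.

\begin{theorem}\label{thm:main}
A law on $\R$ can be recovered if and only if it is thin. More precisely:
\begin{itemize}
\item[(a)] If $F$ is not $L$-thick and $G\ne F$, then under every coupling $\sup_n|S_n-T_n|>L/2$ almost surely.
\item[(b)] There is a single sequence of estimators that recovers every thin law.
\item[(c)] There is an absolute constant $K_0$ with the following property. If $F$ is $L$-thick and $A$ is any Borel set other than $\emptyset$ and $\R$, then $F$ is $K_0L$-confusable with a law $G$ such that $G(A)\ne F(A)$.
\end{itemize}
\end{theorem}

Thus bounded errors either leave all of $F$ identifiable, or leave $F(A)$ unidentifiable for every nontrivial set $A$. Parts (a) and (c) also locate the critical error size. If $L(F)$ is the infimum of the $L$ for which $F$ is $L$-thick, then the infimum of the $C$ for which $F$ is $C$-confusable with another law lies between $L(F)/2$ and $K_0L(F)$.

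\begin{example}[Regular densities]\label{ex:regular}
Let $F$ have density $e^{-v}$ with $v$ Lipschitz. For each $L$, the mass $F([x-L,x+L])$ is comparable to $e^{-v(x)}$. Hence $F$ can be recovered if and only if $\int v(x)(1+x^2)^{-1}\dd x=\infty$. When the integral converges, arbitrarily small errors prevent recovery. This happens for the Cauchy and Student laws. The law with density proportional to $\exp(-|x|/\log^\gamma(e+|x|))$, $\gamma\ge0$, can be recovered exactly when $\gamma\le1$.
\end{example}

\subsection{An informal account of the argument}

A bounded error changes each step by a bounded amount. It also changes the sum of a long block of steps by only a bounded amount. We can therefore multiply $e^{\lambda X_i}$ over a block, and discard the blocks that contain a step above $w$, at a cost that does not grow with the block length. This reveals the Laplace transform of $F$ truncated at $w$, up to a bounded uncertainty in $w$. The information is very accurate wherever $F$ has little mass near $w$. For a thin law there are enough such places to determine $F$.

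For a thick law, we find a component $\mu$ of $F$ and a smooth law $B$ with $\mu*B=B*B$. A $\mu$-step followed by a $B$-step can then be replaced by two $B$-steps by moving only the point between them. Sweeping backward through time converts the entire walk and moves each of its points just once.

\subsection{Comparison to earlier results}

B\'artfai \cite{Bar} proved that $F$ is determined, even under errors $o(\log n)$, if its moment generating function is finite near zero. Erd\H os and R\'enyi \cite{ER} derived this from their law of large numbers. The strong approximation theorem of Koml\'os, Major and Tusn\'ady \cite{KMT} shows that $o(\log n)$ cannot be replaced by $O(\log n)$; see \cite[Chapter 2]{CR} for an account.

The closest earlier work is that of Hal\'asz and Major \cite{HM}, who showed that the problem cannot be solved for general laws even when the errors are bounded by a constant. Theorem~\ref{thm:main} decides the question for each individual law. This includes singular laws, laws with unrelated left and right tails, and laws with irregular tails. We rely on the published summary of \cite{HM} and have not consulted its full text. We therefore claim no priority for special cases with regular two-sided tails, such as the symmetric laws in Example~\ref{ex:regular}. We know of no earlier necessary and sufficient condition valid for all laws.

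\section{Identifiability via truncated Laplace transforms}

In this section we prove Theorem~\ref{thm:main}(a).

\subsection{Adjacent laws}

\begin{definition}
Two laws $F$ and $G$ are \emph{$L$-adjacent} if, for all $s\in\{-1,1\}$, $\lambda>0$ and $w\in\R$,
\begin{equation}\label{eq:adj}
\int_{sx\le w}e^{\lambda sx}\dd F(x)\le\int_{sx\le w+L}e^{\lambda sx}\dd G(x),
\end{equation}
and the same holds with $F$ and $G$ interchanged.
\end{definition}

By monotone convergence, \eqref{eq:adj} then also holds with strict inequalities in both domains of integration.

\begin{proposition}\label{prop:adj}
If $\Prob(\sup_n|S_n-T_n|\le L/2)>0$ under some coupling, then $F$ and $G$ are $L$-adjacent.
\end{proposition}

\begin{proof}
On this event, the sums of the $X_i$ and of the $Y_i$ over any interval of indices differ by at most $L$. So for every block $I$ of $\ell$ consecutive indices,
\[
\prod_{i\in I}e^{\lambda sX_i}\mathbf 1\{sX_i\le w\}
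\le e^{\lambda L}\prod_{i\in I}e^{\lambda sY_i}\mathbf 1\{sY_i\le w+L\}.
\]
Both products are bounded. Average over disjoint blocks and apply the strong law to each side. The $\ell$-th powers of the two sides of \eqref{eq:adj} then satisfy the desired inequality up to the factor $e^{\lambda L}$. Take $\ell$-th roots and let $\ell\to\infty$. The argument is symmetric in $F$ and $G$.
\end{proof}

\subsection{A uniqueness theorem}

\begin{theorem}\label{thm:unique}
If $F$ is $L$-adjacent to a law $G\ne F$, then $F$ is $L$-thick.
\end{theorem}

Together with Proposition~\ref{prop:adj}, this gives Theorem~\ref{thm:main}(a). The proof uses the following classical estimate; see \cite[Theorem III.68]{Tsuji} or \cite[Lemma 2.1]{BEL}.

\begin{theorem}[Carleman--Tsuji]\label{thm:CT}
Let $u\ge0$ be a nonconstant continuous subharmonic function on $\mathbb C$ that has a zero on every circle $|\zeta|=r$. Let $\theta(r)$ be the angular measure of the part of this circle on which $u>0$. There are constants $r_0>0$ and $c$ such that, for all $R>r_0$,
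\[
\int_{r_0}^R\frac{\pi\dd r}{r\theta(r)}\le\log\max_{|\zeta|=2R}u(\zeta)+c.
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
Put $H=G-F$ and $h(w)=-\log F([w-L,w+L])\in[0,\infty]$. On the closed upper half-plane, define
\[
f(\zeta)=\int_\R\frac{\dd H(x)}{\zeta+i-x}.
\]
This function is holomorphic and $|f|\le2$. On the real axis, $-\operatorname{Im}f$ is the convolution of $H\ne0$ with $(1+x^2)^{-1}$, whose Fourier transform has no zeros. Hence $f\not\equiv0$.

\emph{Step 1: $f$ is small above places where $F$ has little mass.}
Fix $w$. Adjacency bounds each truncated integral of $G$ above and below by integrals of $F$ truncated at $w\pm L$. Therefore, for $\lambda>0$,
\begin{equation}\label{eq:small}
\Bigl|\int_{x\le w}e^{\lambda(x-w)}\dd H\Bigr|\le e^{\lambda L-h(w)},\qquad
\Bigl|\int_{x>w}e^{-\lambda(x-w)}\dd H\Bigr|\le e^{\lambda L-h(w)}.
\end{equation}
Write $f=f_-+f_+$, where the two terms integrate over $x\le w$ and $x>w$. Both are bounded by $2$. For real $\zeta\ge w+L+1$,
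\[
f_-(\zeta)=\int_0^\infty e^{-\lambda(\zeta+i-w)}\int_{x\le w}e^{\lambda(x-w)}\dd H(x)\dd\lambda,
\]
so $|f_-(\zeta)|\le e^{-h(w)}$ by \eqref{eq:small}. In the same way, $|f_+(\zeta)|\le e^{-h(w)}$ for real $\zeta\le w-L-1$.

Let $R\ge L+1$, and let $\zeta=x+iy$ satisfy $y>0$ and $|\zeta-w|\le R$. Seen from $\zeta$, each of these two rays has harmonic measure at least
\[
\frac1\pi\arctan\frac{y}{2R}\ge\frac y{8R}.
\]
The nonpositive subharmonic functions $\log|f_\pm/2|$ are bounded above by their Poisson integrals. Thus
\begin{equation}\label{eq:disc}
|f(\zeta)|\le4\exp\Bigl(-\frac{h(w)y}{8R}\Bigr).
\end{equation}
In particular $h(w)<\infty$, since $f\not\equiv0$.

\emph{Step 2: a Lipschitz majorant of $h$.}
Choose $\kappa>0$ so large that
\[
u(x+iy)=\bigl(\log|f(x+iy)/4|+\kappa y\bigr)^+
\]
is positive at some point $\zeta_0$ of the upper half-plane. This function vanishes on the real axis. Extended by zero to the lower half-plane, it is continuous and subharmonic on $\mathbb C$, and $u(\zeta)\le\kappa|\zeta|$. By \eqref{eq:disc}, $u$ vanishes on the disc with center $w$ and radius $h(w)/(8\kappa)$, whenever this radius is at least $L+1$.

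Set
\[
\rho(x)=\sup_{w\in\R}\Bigl(\frac{h(w)}{8\kappa}-|x-w|\Bigr).
\]
If $\rho(x)>L+1$, then $u$ vanishes on the open disc with center $x$ and radius $\rho(x)$. Consequently $\rho(x)\le\max(L+1,|x-\zeta_0|)$. So $\rho$ is finite and $1$-Lipschitz, and $8\kappa\rho\ge h$.

\emph{Step 3: integrability.}
We have $\theta(r)\le\pi$. For large $r$ we have $\rho(\pm r)\le2r$, and the discs of Step 2 with centers $\pm r$ give, for each choice of sign,
\[
\pi-\theta(r)\ge\frac{\rho(\pm r)-L-1}{r}.
\]
Theorem~\ref{thm:CT} and the bound $u(\zeta)\le\kappa|\zeta|$ yield
\[
\int_{r_0}^\infty\frac{\pi-\theta(r)}{\pi}\frac{\dd r}r
\le\int_{r_0}^\infty\Bigl(\frac\pi{\theta(r)}-1\Bigr)\frac{\dd r}r<\infty.
\]
Hence $\int_1^\infty\rho(\pm r)r^{-2}\dd r<\infty$. So $\omega=8\kappa\rho$ belongs to $\cW$ and satisfies \eqref{eq:thick}.
\end{proof}

\subsection{Some examples of thin and thick laws}

\begin{example}[One tail suffices]
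Suppose that
\[
\int_1^\infty\frac{-\log F([x,\infty))}{x^2}\dd x=\infty.
\]
Since $F([x-L,x+L])\le F([x-L,\infty))$, the law is thin, however heavy its left tail may be. In particular, a recoverable law need not have any moments. A law whose support misses arbitrarily long intervals is also thin.
\end{example}

The next example shows that the answer is determined neither by the order of the tails nor by the logarithmic integral of the density.

\begin{example}[A Cauchy law with notches]
Fix $\gamma>0$ and put $h_k=2^kk^{-\gamma}$. Multiply the Cauchy density by $e^{-h_k}$ on $[2^k,2^k+k]$ for each $k\ge1$, and normalize. For every $\gamma$, the resulting density $p$ has tail probabilities of order $1/x$, and $\int|\log p|(1+x^2)^{-1}\dd x<\infty$.

For large $k$, a Lipschitz function satisfying \eqref{eq:thick} is at least $h_k$ at the middle of the $k$-th notch. It is then at least $h_k/2$ on an interval of length comparable to $h_k$. These intervals are eventually disjoint, and each contributes at least a constant times $h_k^24^{-k}=k^{-2\gamma}$ to the integral defining $\cW$. Conversely, adding trapezoids of height $h_k$ and slope one to $\log(1+x^2)+\mathrm{const}$ gives \eqref{eq:thick} with contributions of this order. So this law can be recovered if and only if $\gamma\le1/2$.
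\end{example}

\section{Estimation via e-processes}

We now prove Theorem~\ref{thm:main}(b). Our estimator is a penalized version of the minimum-evidence estimator of Wang and Ramdas \cite{WR}. We use their observation that the minimizer of an e-process has no more evidence against it than the truth, against which the evidence stays bounded almost surely.

\subsection{The estimator}

For $s\in\{-1,1\}$, $\lambda>0$ and $w\in\R$, define
\[
k_w(x)=e^{\lambda sx}\min\{1,(w-sx)^+\},\qquad \varphi_G(w)=\int k_w\dd G.
\]
We suppress $s$ and $\lambda$ in the notation. The function $k_w$ is continuous, takes values in $[0,e^{\lambda w}]$, and is nondecreasing in $w$. For a block length $\ell$, let
\[
Q_b(Z,w)=\prod_{j=(b-1)\ell+1}^{b\ell}k_w(Z_j-Z_{j-1}),\qquad b\ge1.
\]
If $\sup_n|Z_n-S_n|\le L/2$, then as in Proposition~\ref{prop:adj},
\begin{equation}\label{eq:sandwich}
e^{-\lambda L}Q_b(S,w-L)\le Q_b(Z,w)\le e^{\lambda L}Q_b(S,w+L).
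\end{equation}
Under step law $G$, the two outer terms have means
\[
V=e^{-\lambda L}\varphi_G(w-L)^\ell,\qquad U=e^{\lambda L}\varphi_G(w+L)^\ell,
\]
and they take values in $[0,R]$, where $R=e^{\lambda L+\lambda\ell(w+L)}$.

A \emph{test} is a tuple $\tau=(s,\lambda,w,\ell,t)$ with $\lambda$, $w$ and $t>0$ rational. Enumerate the tests as $\tau_1,\tau_2,\dots$, and put
\begin{gather*}
M_n^\tau(G,L)=\frac12\prod_{b\le n/\ell}e^{t(Q_b(Z,w)-U)/R-t^2/8}
+\frac12\prod_{b\le n/\ell}e^{t(V-Q_b(Z,w))/R-t^2/8},\\
M_n(G,L)=\sum_{i\le n}2^{-i}M_n^{\tau_i}(G,L).
\end{gather*}
This measures the evidence against the hypothesis that the step law is $G$ and the errors are at most $L/2$. We choose $(\hat F_n,\hat L_n)$ so that
\begin{equation}\label{eq:est}
M_n(\hat F_n,\hat L_n)+\hat L_n<1+\inf_{G,\;L\in\mathbb N}\bigl\{M_n(G,L)+L\bigr\}.
\end{equation}
The map $G\mapsto M_n(G,L)$ is weakly continuous. We may therefore take the first suitable pair in a fixed countable dense list, which makes the estimator measurable.

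\subsection{Consistency}

\begin{theorem}\label{thm:est}
Let the step law $F$ be arbitrary, and assume \eqref{eq:model}. Almost surely, $(\hat F_n)$ is tight and each of its weak limit points is $L$-adjacent to $F$ for some $L$.
\end{theorem}

The proof is in Appendix~\ref{app:est}. To deduce Theorem~\ref{thm:main}(b), let $F$ be thin. By Theorem~\ref{thm:unique}, it is adjacent to no other law. If $F$ is the step law, then $\hat F_n\to F$ almost surely. Under any other step law, $F$ is almost surely not a limit point.

\section{Bounded couplings for thick laws}

It remains to prove Theorem~\ref{thm:main}(c). The proofs of the three lemmas below are in the appendix.

\subsection{Slowly varying densities and flat measures}

We first place a density under the weight $e^{-\omega}$ whose derivatives are all controlled by its value at the same point. This is where the Beurling--Malliavin theorem enters.

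\begin{lemma}\label{lem:B}
For $\omega\in\cW$ and $a>0$, there is a smooth probability density $B>0$ such that $Be^{\omega}$ is bounded and
\[
|B^{(k)}(x)|\le a^kB(x)\qquad\text{for all }k\ge0,\ x\in\R.
\]
\end{lemma}

Next we need measures, possibly singular, that act like Lebesgue measure on such functions.

\begin{definition}
A positive measure $m$ on $\R$ is \emph{$D$-flat} if there are functions $N_1,N_2,\dots$ with $\|N_k\|_\infty\le D^k$ such that, for all $u<v$ and $k\ge1$,
\[
N_1(v)-N_1(u)=m((u,v])-(v-u),\qquad N_{k+1}(v)-N_{k+1}(u)=\int_u^vN_k(x)\dd x.
\]
\end{definition}

For $0<d\le1$ and $x\in\R$, the lattice measure $m_{d,x}=d\sum_{j\in\mathbb Z}\delta_{x+jd}$ is $1$-flat: take successive periodic antiderivatives with mean zero. Flat measures can also be placed on an arbitrary support with bounded gaps.

\begin{lemma}\label{lem:flat}
There is an absolute constant $D\ge1$ with the following property. For each $j\in\mathbb Z$, let $F_j$ be a probability measure on $I_j=[j-\frac12,j+\frac12]$. Then $(1+f)\sum_jF_j$ is $D$-flat for some continuous $f$ with $|f|\le1/2$.
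\end{lemma}

From now on $D$ is this constant and $a=1/(16D)$.

\begin{lemma}\label{lem:quantile}
Let $m$ be $D$-flat. Let $g>0$ be smooth and integrable, with $|g^{(k)}|\le(2a)^kg$ for all $k$. Then $\int g\dd m=\int g\dd x$, and for all $w$,
\begin{equation}\label{eq:quantile}
\int_{-\infty}^{w-2D}g\dd x\le\int_{(-\infty,w]}g\dd m\le\int_{-\infty}^{w+2D}g\dd x.
\end{equation}
\end{lemma}

\subsection{The backward sweep}

\begin{theorem}\label{thm:sweep}
Let $B$ be as in Lemma~\ref{lem:B}, and let $m$ be $D$-flat. Then $\mu=Bm$ is a probability measure, and it is $2D$-confusable with $\beta=B\dd x$.
\end{theorem}

\begin{proof}
Lemma~\ref{lem:quantile} with $g=B$ shows that $\mu$ has mass one.

\emph{Step 1: one exchange.}
For $\sigma\in\R$, put $g_\sigma(x)=B(x)B(\sigma-x)$. By the Leibniz rule, Lemma~\ref{lem:quantile} applies to every $g_\sigma$. Let $X\sim\mu$ and $Y\sim\beta$ be independent, and let $\Sigma=X+Y$. The pair $(X,\Sigma)$ has law $g_\sigma(x)\,m(\mathrm dx)\dd\sigma$. For two independent variables with law $\beta$, the corresponding law is $g_\sigma(x)\dd x\dd\sigma$.

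By Lemma~\ref{lem:quantile}, these two laws have the same $\sigma$-marginal. By \eqref{eq:quantile}, their conditional quantile functions given $\sigma$ differ by at most $2D$. The conditional quantile coupling, using an independent uniform variable, therefore produces an $X'$ with
\[
|X'-X|\le2D,\qquad (X',\Sigma-X')\sim\beta\otimes\beta.
\]
We call the passage from $(X,Y)$ to $(X',\Sigma-X')$ an \emph{exchange}.

\emph{Step 2: a finite horizon.}
Start with $n+1$ steps having joint law $\mu^{\otimes n}\otimes\beta$. For $j=n,n-1,\dots,1$, apply an exchange to steps $j$ and $j+1$, with fresh randomness each time. By induction, this exchange takes the joint law from
\[
\mu^{\otimes j}\otimes\beta^{\otimes(n+1-j)}\qquad\text{to}\qquad\mu^{\otimes(j-1)}\otimes\beta^{\otimes(n+2-j)}.
\]
It moves the $j$-th partial sum by at most $2D$ and leaves all other partial sums unchanged. At the end the steps are i.i.d.\ with law $\beta$, and each of the first $n$ partial sums has been moved once. So the two walks are coupled within $2D$ up to time $n$.

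\emph{Step 3: the infinite horizon.}
Extend each of these couplings by independent steps. The resulting laws on $\R^{\mathbb N}\times\R^{\mathbb N}$ have fixed marginals, so they are tight. Each constraint $|S_j-T_j|\le2D$ defines a closed set. Any weak limit point is therefore a coupling that satisfies all of them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(c)]
After scaling by $1/(2L)$ we may assume $L=1/2$. Take $B$ from Lemma~\ref{lem:B} for the function $\omega$ in \eqref{eq:thick}. Let $F_j$ be $F$ conditioned on $I_j$, and let $m=(1+f)\sum_jF_j$ be given by Lemma~\ref{lem:flat}. On $I_j$ we have $B\le e^{a/2}B(j)$. Hence
\[
\mu:=Bm\le\tfrac32e^{a/2}\sum_jB(j)e^{\omega(j)}F|_{I_j}\le\mathrm{const}\cdot F.
\]
So $F=q\mu+(1-q)F_*$ for some $q\in(0,1)$ and some law $F_*$. For $0<d\le1$ and $x\in\R$, define
\[
G_{d,x}=qBm_{d,x}+(1-q)F_*.
\]
By Theorem~\ref{thm:sweep}, both $\mu$ and $Bm_{d,x}$ are $2D$-confusable with $\beta$. Gluing the two couplings along the $\beta$-walk shows that they are $4D$-confusable with each other.

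Now mark each time independently with probability $q$. At the marked times, feed in the successive steps of this coupled pair. At the other times, give both walks the same independent $F_*$-step. The resulting walks have step laws $F$ and $G_{d,x}$, and they stay within $4D$. In the original scale the distance is $8DL$, so we take $K_0=8D$.

Finally, suppose that $G_{d,x}(A)=F(A)$ for all $d$ and $x$. Then, for some constant $c$,
\begin{equation}\label{eq:lattice}
d\sum_{j\in\mathbb Z}(\mathbf 1_AB)(x+jd)=c\qquad\text{for all }0<d\le1,\ x\in\R.
\end{equation}
Integrating against $e^{\pm2\pi ix/d}$ over $[0,d]$ shows that the Fourier transform of $\mathbf 1_AB$ vanishes outside $[-2\pi,2\pi]$. Thus $\mathbf 1_AB$, and hence $\mathbf 1_A$, agrees almost everywhere with a continuous function. So $A$ or its complement is Lebesgue null. As \eqref{eq:lattice} holds for the complement with $1-c$ in place of $c$, we may assume that $A$ is null. Averaging over $x$ gives $c=0$, whereas any $x\in A$ gives $c>0$. This contradiction completes the proof.
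\end{proof}

\section{Discussions}

\subsection{Slowly growing errors}

A thin law always tolerates somewhat more than bounded errors.

\begin{corollary}\label{cor:slow}
A law $F$ is thin if and only if there is a sequence $r_n\to\infty$ such that no law $G\ne F$ admits a coupling with $S_n-T_n=O(r_n)$ almost surely.
\end{corollary}

The proof, in Appendix~\ref{app:slow}, is by compactness. We do not determine the largest admissible rate $r_n$ for a given thin law. Nor do we describe all the laws that are confusable with a given thick law.

\subsection{Other related work}

Convergence of the integral in Example~\ref{ex:regular} is Krein's condition from the moment problem. Lipschitz weights and logarithmic integrals are standard in the gap theorems of Beurling and de Branges; see \cite{Koosis}, and \cite{MP} for versions concerning the determinacy of measures. Those theorems start from a Fourier transform that vanishes on an interval. Theorem~\ref{thm:unique} is in the same tradition, but starts from the inequalities \eqref{eq:adj}.

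The failure of cancellation in convolution, which underlies our exchange, goes back to examples of Gnedenko and Khinchin; see \cite[Chapter XV]{Feller}. Lemma~\ref{lem:flat} is a perturbation argument of the kind used in irregular sampling since Duffin and Schaeffer \cite{DS}.

\section{Summary}

A step law can be recovered from partial sums with bounded errors exactly when it is thin. For thin laws, the data determine the truncated Laplace transforms accurately enough to force uniqueness, and one estimator is consistent for all of them. For thick laws, a backward sweep of two-step exchanges changes the law while moving the path by a bounded amount. The smallest such amount is comparable to the scale $L(F)$ at which the law becomes thick.

\begin{thebibliography}{99}
\bibitem{Bar} P. B\'artfai. Die Bestimmung der zu einem wiederkehrenden Prozess geh\"orenden Verteilungsfunktion aus den mit Fehlern behafteten Daten einer einzigen Realisation. \emph{Studia Sci. Math. Hungar.} 1 (1966), 161--168.
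\bibitem{BEL} W. Bergweiler, A. Eremenko and J. K. Langley. Real entire functions with real zeros and a conjecture of Wiman. arXiv:math/0207229.
\bibitem{BM} A. Beurling and P. Malliavin. On Fourier transforms of measures with compact support. \emph{Acta Math.} 107 (1962), 291--309.
\bibitem{CR} M. Cs\"org\H o and P. R\'ev\'esz. \emph{Strong Approximations in Probability and Statistics}. Academic Press, 1981.
\bibitem{DS} R. J. Duffin and A. C. Schaeffer. A class of nonharmonic Fourier series. \emph{Trans. Amer. Math. Soc.} 72 (1952), 341--366.
\bibitem{ER} P. Erd\H os and A. R\'enyi. On a new law of large numbers. \emph{J. Analyse Math.} 23 (1970), 103--111.
\bibitem{Feller} W. Feller. \emph{An Introduction to Probability Theory and Its Applications}, Vol. II, 2nd ed. Wiley, 1971.
\bibitem{HM} G. Hal\'asz and P. Major. Reconstructing the distribution from partial sums of samples. \emph{Ann. Probab.} 5 (1977), 987--998.
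\bibitem{KMT} J. Koml\'os, P. Major and G. Tusn\'ady. An approximation of partial sums of independent RV's, and the sample DF. I, II. \emph{Z. Wahrsch. Verw. Gebiete} 32 (1975), 111--131; 34 (1976), 33--58.
\bibitem{Koosis} P. Koosis. \emph{The Logarithmic Integral I}. Cambridge University Press, 1988.
\bibitem{MNH} J. Mashreghi, F. Nazarov and V. Havin. Beurling--Malliavin multiplier theorem: the seventh proof. \emph{St. Petersburg Math. J.} 17 (2006), 699--744.
\bibitem{MP} M. Mitkovski and A. Poltoratski. Determinacy for measures. arXiv:1406.0025.
\bibitem{Tsuji} M. Tsuji. \emph{Potential Theory in Modern Function Theory}. Maruzen, 1959.
\bibitem{WR} H. Wang and A. Ramdas. M-estimation with e-statistics. arXiv preprint, May 2026.
\end{thebibliography}

\appendix

\section{Omitted proofs}

\subsection{Proof of Theorem~\ref{thm:est}}\label{app:est}

We begin with a deterministic lemma.

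\begin{lemma}\label{lem:limit}
Let $F,G_1,G_2,\dots$ be laws and let $K$ be a positive integer. Suppose that, for all $s$, all $\ell$, and all rational $\lambda>0$ and $w$,
\begin{equation}\label{eq:limit}
\begin{aligned}
\varphi_F(w-K)^\ell&\le e^{2\lambda K}\liminf_n\varphi_{G_n}(w+K)^\ell,\\
\limsup_n\varphi_{G_n}(w-K)^\ell&\le e^{2\lambda K}\varphi_F(w+K)^\ell.
\end{aligned}
\end{equation}
Then $(G_n)$ is tight, and its weak limit points are $(2K+1)$-adjacent to $F$.
\end{lemma}

\begin{proof}
Taking $\ell$-th roots and letting $\ell\to\infty$ removes the powers and the factor $e^{2\lambda K}$. The first inequality then gives
\[
\varphi_F(w-K)\le e^{\lambda(w+K)}\liminf_nG_n\{x:sx\le w+K\}.
\]
Letting $\lambda\downarrow0$, we obtain
\[
F\{x:sx\le w-K-1\}\le\liminf_nG_n\{x:sx\le w+K\}.
\]
This holds for both signs $s$, which proves tightness.

A limit point $G$ satisfies $\varphi_F(w-K)\le\varphi_G(w+K)$ and $\varphi_G(w-K)\le\varphi_F(w+K)$ for rational $\lambda>0$ and $w$. By continuity the same holds for all $\lambda>0$ and $w$. Adjacency follows from
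\[
k_w(x)\le e^{\lambda sx}\mathbf 1\{sx\le w\}\le k_{w+1}(x).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:est}]
Fix $L\in\mathbb N$. In $M_n^\tau(F,L)$, replace $Q_b(Z,w)$ by the right side of \eqref{eq:sandwich} in the first product, and by the left side in the second. By Hoeffding's lemma, the result is a nonnegative supermartingale in the filtration of $(S_n)$, with initial value one. So is the sum over all tests with weights $2^{-i}$, and this sum is therefore almost surely bounded in $n$. On the event $\sup_n|Z_n-S_n|\le L/2$, it dominates $M_n(F,L)$. The domination is pathwise, so the errors need not be adapted.

There are countably many $L$. By \eqref{eq:model} and \eqref{eq:est}, there is almost surely a random integer $K$ such that, for all $n$,
\[
|Z_n-S_n|\le K/2,\qquad M_n(\hat F_n,\hat L_n)+\hat L_n\le K.
\]
We also work on the event of probability one on which the strong law holds for all the sequences $(Q_b(S,w))_b$ with rational parameters.

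Fix a test $\tau_i$. Let $N=\lfloor n/\ell\rfloor$, let $\bar Q_n$ be the average of $Q_b(Z,w)$ over $b\le N$, and let $U_n,V_n,R_n$ be the values of $U,V,R$ at $(\hat F_n,\hat L_n)$. For large $n$, each product in $M_n^{\tau_i}(\hat F_n,\hat L_n)$ is at most $2^{i+1}K$. Hence
\[
\max\{\bar Q_n-U_n,\;V_n-\bar Q_n\}\le R_n\Bigl(\frac t8+\frac{\log(2^{i+1}K)}{Nt}\Bigr).
\]
The sequence $R_n$ is bounded, since $\hat L_n\le K$. Neither $R_n$ nor the left side depends on $t$. Letting $n\to\infty$ and then $t\downarrow0$ shows that the left side has nonpositive upper limit.

Now use \eqref{eq:sandwich} with $L=K$, the strong law, and $\hat L_n\le K$. We get
\begin{gather*}
e^{-\lambda K}\varphi_F(w-K)^\ell\le\liminf_n\bar Q_n\le e^{\lambda K}\liminf_n\varphi_{\hat F_n}(w+K)^\ell,\\
e^{-\lambda K}\limsup_n\varphi_{\hat F_n}(w-K)^\ell\le\limsup_n\bar Q_n\le e^{\lambda K}\varphi_F(w+K)^\ell.
\end{gather*}
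So Lemma~\ref{lem:limit} applies with $G_n=\hat F_n$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:B}}

We use the multiplier theorem in the following form \cite{BM,MNH}.

\begin{theorem}[Beurling--Malliavin]\label{thm:BM}
For $\Omega\in\cW$ and $\varepsilon>0$, there is a nonzero entire function $g$ of exponential type at most $\varepsilon$ such that $|g|\le e^{-\Omega}$ on $\R$.
\end{theorem}

\begin{proof}[Proof of Lemma~\ref{lem:B}]
Put $\varepsilon=a/44$. We are free to enlarge $\omega$ within $\cW$. After adding $\log(1+|x|)$, we may assume that $e^{-2\omega}$ is integrable.

\emph{Step 1: we may assume that $\omega$ is $\varepsilon$-Lipschitz.}
Let $\Lambda\ge\varepsilon$ be a Lipschitz constant of $\omega$, and let $\Pi(\mathrm dx)=(1+x^2)^{-1}\dd x$. Let $J_y\subset J_y^*$ be the open intervals with center $y$ and radii $\omega(y)/(2\Lambda)$ and $\omega(y)/\varepsilon$. On $J_y$ we have $\omega\ge\omega(y)/2$. Since $\int\omega\dd\Pi<\infty$, this forces $\omega(y)=o(|y|)$. Therefore
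\[
\omega_\varepsilon(x)=\sup_y\{\omega(y)-\varepsilon|x-y|\}
\]
is a finite $\varepsilon$-Lipschitz majorant of $\omega$.

Choose $y_0\ge1$ such that $\omega(y)\le\varepsilon|y|/2$ for $|y|\ge y_0$. For these $y$, the density of $\Pi$ varies by a bounded factor on $J_y^*$. Hence $\Pi(J_y^*)\le C\,\Pi(J_y)$, with $C$ independent of $y$.

Let $t>\max_{|y|\le y_0}\omega(y)$. The open set $\{\omega_\varepsilon>t\}$ is covered by the $J_y^*$ with $\omega(y)>t$, and the corresponding $J_y$ lie in $\{\omega>t/2\}$. Each compact subset has a finite subcover in which no point is covered more than twice. Thus
\[
\Pi\{\omega_\varepsilon>t\}\le2C\,\Pi\{\omega>t/2\}.
\]
Integrating in $t$ shows that $\omega_\varepsilon\in\cW$. We replace $\omega$ by $\omega_\varepsilon$.

\emph{Step 2: the derivatives of a multiplier.}
Take $g$ from Theorem~\ref{thm:BM} with $\Omega=4\omega$. Since $g$ is bounded on $\R$ and has type at most $\varepsilon$, the value $\log|g(x+iy)|$ is at most $\varepsilon|y|$ plus the Poisson integral of $-4\omega$.

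Suppose that $|y|\le\omega(x)/(2\varepsilon)$. Then $\omega\ge\omega(x)/2$ on $[x-|y|,x+|y|]$, and this interval has harmonic measure $1/2$. So the Poisson integral is at most $-\omega(x)$. For larger $|y|$, it is at most $0\le2\varepsilon|y|-\omega(x)$. In both cases $|g(x+iy)|\le e^{3\varepsilon|y|-\omega(x)}$. By the Lipschitz property,
\[
|g(x+z)|\le e^{4\varepsilon|z|-\omega(x)}\qquad(x\in\R,\ z\in\mathbb C).
\]
Cauchy's estimate on the circle of radius $k/(4\varepsilon)$ gives
\begin{equation}\label{eq:der}
|g^{(k)}(x)|\le(4e\varepsilon)^ke^{-\omega(x)}\le(a/4)^ke^{-\omega(x)}.
\end{equation}

\emph{Step 3: a sum of squares.}
Define
\[
B_0(x)=\sum_{k\ge0}(a/2)^{-2k}|g^{(k)}(x)|^2.
\]
By \eqref{eq:der}, $B_0\le\frac43e^{-2\omega}$, and the series may be differentiated term by term any number of times. Also $B_0>0$, because a nonzero entire function has no zero of infinite order. By the Leibniz rule and the Cauchy--Schwarz inequality,
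\[
|B_0^{(j)}|\le\sum_{i=0}^j\binom ji\sum_{k\ge0}(a/2)^{-2k}|g^{(k+i)}|\,|g^{(k+j-i)}|
\le\sum_{i=0}^j\binom ji(a/2)^jB_0=a^jB_0.
\]
We take $B=B_0/\int B_0$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:flat}}

\begin{proof}
For $x\in[j-\frac12,j+\frac12)$, put $E(x)=F_j((-\infty,x])-(x-j+\frac12)$. Then $|E|\le1$ and $\mathrm dE=\sum_jF_j-\mathrm dx$. Fix a real Schwartz function $\eta$ whose Fourier transform equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Write $\eta_b(x)=b\eta(bx)$.

Consider the Banach space of $C^1$ functions with finite norm $\|f\|=\max\{\|f\|_\infty,\|f'\|_\infty/b\}$, and on it the affine map
\[
\Phi(f)=-\eta_b*\bigl((1+f)\,\mathrm dE\bigr)=-\eta_b'*\bigl((1+f)E\bigr)+\eta_b*(f'E).
\]
Since $\|\eta_b^{(i)}\|_1=b^i\|\eta^{(i)}\|_1$, there is an absolute constant $c$ such that
\[
\|\Phi(0)\|\le cb,\qquad\|\Phi(f_1)-\Phi(f_2)\|\le cb\,\|f_1-f_2\|.
\]
Take $b=1/(3c)$. Then $\Phi$ is a contraction, and its fixed point $f$ satisfies $\|f\|\le1/2$.

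Put $m=(1+f)\sum_jF_j$ and $\nu=(1+f)\,\mathrm dE$. The total variation of $\nu$ on any unit interval is at most $6$. The fixed point equation gives
\[
m-\mathrm dx=\nu+f\dd x=\nu-(\eta_b*\nu)\dd x.
\]
Let $\chi_b(x)=\mathbf 1\{x\ge0\}-\int_{-\infty}^x\eta_b$. This function decays rapidly, its distributional derivative is $\delta_0-\eta_b$, and its Fourier transform vanishes on $[-b,b]$. In particular $\eta_{b/2}*\chi_b=0$. Define
\[
N_1=\chi_b*\nu,\qquad N_{k+1}=\chi_{b/2}*N_k.
\]
Then $N_1$ has the required increments and is bounded by an absolute constant. Moreover,
\[
N_{k+1}'=N_k-\eta_{b/2}*N_k=N_k,\qquad\|N_{k+1}\|_\infty\le\|\chi_{b/2}\|_1\|N_k\|_\infty.
\]
So $m$ is $D$-flat for an absolute constant $D\ge1$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:quantile}}

\begin{proof}
Integrate $g$ against $m-\mathrm dx=\mathrm dN_1$ over $(u,w]$, and integrate by parts $k$ times. The remaining integral is at most $(2aD)^k\int g=8^{-k}\int g$ in absolute value. Letting $k\to\infty$, we obtain
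\[
\int_{(u,w]}g\dd m-\int_u^wg\dd x=W(w)-W(u),\qquad W=\sum_{k\ge0}(-1)^kg^{(k)}N_{k+1},
\]
where $|W|\le\frac87Dg$. Both $g$ and $g'$ are integrable, so $g$ and $W$ tend to zero at $\pm\infty$. Hence the total masses agree, and the two distribution functions differ at $w$ by $W(w)$.

Finally, $|(\log g)'|\le1/(8D)$. The integral of $g$ over each of $[w-2D,w]$ and $[w,w+2D]$ is therefore at least
\[
2De^{-1/4}g(w)\ge\tfrac87Dg(w)\ge|W(w)|.
\]
This gives \eqref{eq:quantile}.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:slow}}\label{app:slow}

\begin{proof}
If $F$ is thick, Theorem~\ref{thm:main}(c) rules out such a sequence. Let $F$ be thin, and fix a positive integer $K$. We claim that there is an $n_K$ such that every law $G$ admitting a coupling with
\begin{equation}\label{eq:finite}
\Prob\Bigl(\max_{j\le n_K}|S_j-T_j|\le K/2\Bigr)\ge\frac12
\end{equation}
is within L\'evy distance $1/K$ of $F$.

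Otherwise, choose for each $n$ a law $G_n$ at distance more than $1/K$ from $F$ that satisfies \eqref{eq:finite} with $n$ in place of $n_K$. Fix $s,\lambda,w,\ell$. The block variables $Q_b$ are bounded uniformly in the step law. By Chebyshev's inequality, their averages up to time $n$ are within $o(1)$ of their means with probability tending to one, for both walks. On the event in \eqref{eq:finite}, the comparison \eqref{eq:sandwich} holds between the two walks up to time $n$, in both directions, with $L=K$. This gives \eqref{eq:limit}. Lemma~\ref{lem:limit} and Theorem~\ref{thm:unique} now imply $G_n\to F$, a contradiction.

We may take $0=n_0<n_1<n_2<\cdots$. Put $r_n=\sqrt K$ for $n_{K-1}<n\le n_K$. If $\sup_n|S_n-T_n|/r_n$ is almost surely finite under some coupling, then \eqref{eq:finite} holds for all large $K$. Hence $G=F$.
\end{proof}

\end{document}
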